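\documentclass[reqno,10pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}\newcommand{\Sb}{\mathbb S}
\newcommand{\E}{\mathbb E}\newcommand{\Ab}{\mathbb A}\newcommand{\Pb}{\mathbb P}
\newcommand{\A}{\mathcal A}\newcommand{\M}{\mathcal M}\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}\newcommand{\weakly}{\rightharpoonup}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\curl}{curl}
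\DeclareMathOperator{\rank}{rank}

\title[Quasiconvexity without constant rank]{Quasiconvexity without constant rank: Aperiodic microstructures and the failure of lower semicontinuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $\A$ is a differential operator of constant rank, an integral functional is weakly lower semicontinuous on $\A$-free fields exactly when its integrand satisfies Jensen's inequality for periodic $\A$-free fields. We show that this theorem of Fonseca and M\"uller is false without the rank hypothesis in every dimension $d\ge2$, even if all almost periodic fields are admitted as test fields. The counterexamples are smooth gradients with values in a subspace of matrices. They oscillate along nilmanifolds, and an arithmetic obstruction prevents almost periodic fields from imitating them. For $d\ge3$ the rank changes only on finitely many rational lines and planes. For planar operators of this rational type, in contrast, we prove that the theorem holds unchanged.
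\end{abstract}

\maketitle

\section{Introduction}
Let $E$ be a linear subspace of $\R^{N\times d}$ and let $\Omega\subset\R^d$ be open and bounded. The subject of this paper is the weak lower semicontinuity of functionals such as
\begin{align}\label{functional}
v\mapsto\int_\Omega f(\nabla v)\dd x,\qquad\text{where $v:\Omega\to\R^N$ satisfies $\nabla v\in E$ almost everywhere.}
\end{align}

When $E$ is the whole space, Morrey's theorem \cite{Mor} says that only periodic oscillations need to be tested. Fonseca and M\"uller \cite{FM} extended this principle to all linear differential constraints of constant rank, and the cell formulas of relaxation and homogenization \cite{BFL,FK} rest on it. Constant rank is easily lost, however. Restricting the gradient to a subspace can destroy it, and so can the passage to a thin-film limit \cite{KR}. Kreisbeck and Kr\"omer meet this obstacle in \cite[Section~7]{KK}, where it keeps them from applying the homogenization theorem to the reduced model.

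To our knowledge it has remained open whether the rank hypothesis is more than a requirement of the proof. The known results without it are all positive. They concern quadratic integrands \cite{Tar}, diagonal matrices \cite{Mul,LMM}, triangular $2\times2$ matrices \cite{HKL}, and operators that satisfy a compact domination condition \cite{CR}. Guerra and Rai\c t\u a \cite{GR} showed that the projection estimate behind the classical proof is equivalent to constant rank, and pointed to the absence of a general theory.

Some care is needed in posing the question. For $E=\R(1,\sqrt2)\subset\R^{1\times2}$ there are oscillating gradients in $E$, but no $\Z^2$-periodic ones. Accidents of this kind disappear once arbitrary superpositions of plane waves are allowed. We write $\M$ for the mean value of an almost periodic function in the sense of Bohr.

\begin{definition}\label{def:qc}
A continuous function $f:E\to\R$ is quasiconvex on $E$ if
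\begin{align}\label{jensen}
f(\M(u))\le\M(f(u))
\end{align}
for all smooth $\Z^d$-periodic curl-free fields $u:\R^d\to E$. It is almost periodically quasiconvex on $E$ if \eqref{jensen} holds for all almost periodic curl-free fields $u:\R^d\to E$.
\end{definition}

The second notion includes test fields that are periodic with respect to any lattice. We say that $E$ is of \emph{rational type} if there are finitely many subspaces of $\R^d$, each spanned by rational vectors, such that $\dim\{c\in\R^N:c\otimes\xi\in E\}$ depends only on which of them contain $\xi\neq0$. Our main result is that even the stronger notion does not give lower semicontinuity.

\begin{theorem}[Aperiodic microstructures for $d\ge2$]\label{thm:grad}
For every $d\ge2$ there are a subspace $E\subset\R^{N\times d}$ spanned by integer matrices, a Lipschitz function $f:E\to[0,\infty)$ that is almost periodically quasiconvex on $E$, and a smooth map $v\in W^{1,\infty}(\R^d;\R^N)$ such that
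\[
\nabla v\in E\quad\text{and}\quad f(\nabla v)=0\quad\text{everywhere,}\qquad\text{while}\quad f(0)>0.
\]
Thus \eqref{functional} is not lower semicontinuous along the sequence $j^{-1}v(j\,\cdot)$, which converges weakly$^*$ to zero in $W^{1,\infty}$. If $d\ge3$, then $E$ can be chosen of rational type.
\end{theorem}

The restriction in the last sentence is sharp.

\begin{theorem}[Lower semicontinuity for rational type, $d=2$]\label{thm:gradplane}
Let $E\subset\R^{N\times2}$ be of rational type, $1<p<\infty$, and let $f:E\to\R$ be continuous with $0\le f\le C(1+|\cdot|^p)$. Then \eqref{functional} is sequentially weakly lower semicontinuous in $W^{1,p}$ if and only if $f$ is quasiconvex on $E$.
\end{theorem}

\begin{remark}
The three-dimensional example is built from a smoothed version of
\[
\exp\bigl(2\pi i\,x\,(\alpha\lfloor\alpha y\rfloor-2\beta\lfloor\beta y\rfloor)\bigr),\qquad\alpha=\sqrt2,\quad\beta=1.
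\]
Its frequency in $x$ stays bounded because $\alpha^2-2\beta^2=0$. The zero set of $f$ records the functional equations of this expression. An almost periodic field can satisfy them, even approximately, only if its own basic frequencies obey $\alpha\otimes\alpha-2\beta\otimes\beta=0$ in $\R\otimes_\Q\R$, and this forces $\alpha=\beta=0$. The same difference between a product and a tensor product underlies Dehn's theorem on dissections of rectangles \cite{Deh}. For the relation between such bracket expressions and nilmanifolds see \cite{BL}.
\end{remark}

From now on we use the general language of $\A$-free fields, which is recalled in Section~\ref{sec:pre}. The results are restated in that language in Section~\ref{sec:results}. Section~\ref{sec:counter} contains the counterexamples and does not depend on Sections~\ref{sec:periodic} and~\ref{sec:lsc}, where the positive result is proved.

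\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Let $\Sb\subset\C$ be the unit circle, $e(t)=e^{2\pi it}$, and $\ee(\xi)=(e(\xi_1),e(\xi_2))$ for $\xi\in\R^2$. The torus $\T^r=\R^r/\Z^r$ carries its Haar probability measure, and $Q=(0,1)^d$. For complex vectors or matrices $F$ and $G$, the \emph{phase of $F$ relative to $G$} is $F\cdot\overline G/|F\cdot\overline G|$, or $1$ if this is undefined. Expectations are denoted by $\E$. Constants $C$ may change within a calculation.

\subsection{The $\A$-free framework}
This setting goes back to the work of Murat and Tartar on compensated compactness \cite{Mur,Tar} and to Dacorogna \cite{Dac}. Let
\[
\A=\sum_{k=1}^dA^{(k)}\partial_k,\qquad\Ab(\xi)=\sum_{k=1}^dA^{(k)}\xi_k,\qquad A^{(k)}\in\R^{l\times m}.
\]
For $\xi\ne0$ let $\Pb(\xi)$ be the orthogonal projection onto $\ker\Ab(\xi)$, and put $\Pb(0)=0$. Replacing curl-free fields in Definition~\ref{def:qc} by solutions of $\A u=0$ defines \emph{$\A$-quasiconvex} and \emph{almost periodically $\A$-quasiconvex} functions on $\R^m$. The former is the notion of \cite{FM}. For the latter it suffices to test with trigonometric polynomials, because the Bochner--Fej\'er sums of an almost periodic $\A$-free field are $\A$-free and converge uniformly. The setting of \eqref{functional} corresponds to the restriction of $\curl$ to fields with values in $E\cong\R^m$.

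We use the following conditions.
\begin{itemize}
\item[(R)] \textit{Rational type}\\
There are finitely many subspaces of $\R^d$, spanned by rational vectors, such that $\rank\Ab(\xi)$ depends only on which of them contain $\xi\ne0$.
\item[(C)] \textit{Coordinate type}\\
$\rank\Ab(\xi)$ depends only on which coordinates of $\xi$ vanish.
\item[(H)] \textit{Growth}\\
$f:\R^m\to\R$ is continuous and $0\le f(z)\le C(1+|z|^p)$.
\end{itemize}
For $d=2$ the rank is always maximal outside finitely many lines, and (R) says that these lines are rational.

\subsection{Collection of tools}
Section~\ref{sec:counter} uses Morrey's theorem and the following description of quasiconvex hulls.

\begin{theorem}[{Quasiconvex hulls, \cite{Zha}, \cite[Section~4]{MulLN}}]\label{thm:zhang}
Let $K\subset\R^{N\times d}$ be compact and let $h$ be the quasiconvex envelope of $\dist(\cdot,K)$. Then $h$ is $1$-Lipschitz and $h\ge\dist(\cdot,\operatorname{conv}K)$. Every $z\in K^{qc}:=\{h=0\}$ is the barycenter of a probability measure $\nu$ on $K$ with $\int q\dd\nu=q(z)$ for all minors $q$.
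\end{theorem}

The next two results are needed only in Section~\ref{sec:periodic}. A nilmanifold is a quotient $G/\Gamma$ of a nilpotent Lie group by a cocompact lattice, and a nilsystem is a translation on it.

\begin{theorem}[Host--Kra, \cite{HK}]\label{thm:HK}
Let $S$ be an invertible ergodic transformation of a probability space. For bounded real $F$, the formulas
\[
\|F\|_{U^1}=\Bigl|\int F\Bigr|,\qquad\|F\|_{U^{n+1}}^{2^{n+1}}=\lim_{H\to\infty}\frac1H\sum_{h=1}^H\|F\cdot F\circ S^h\|_{U^n}^{2^n}
\]
define seminorms. For each $n$ there is a factor $\mathcal Z$, which is an inverse limit of nilsystems, such that $\|F\|_{U^n}=0$ if and only if $\E(F|\mathcal Z)=0$.
\end{theorem}

\begin{theorem}[{Orbits on nilmanifolds, \cite[Sections~1 and 2]{Lei}}]\label{thm:leibman}
Every nilsystem embeds into one for which $G$ is connected and simply connected. If $\Z^k$ acts on $G/\Gamma$ through a homomorphism into $G$, then every orbit closure is an orbit of a closed subgroup of $G$ and carries a unique invariant probability measure.
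\end{theorem}

\section{Classes of operators and main results}\label{sec:results}
We begin with the negative result.

\begin{theorem}[Counterexample for $d\ge2$]\label{thm:counter}
Let $d\ge2$ and $1<p<\infty$. There are an operator $\A$ with integer coefficients, which satisfies (R) if $d\ge3$, a smooth almost periodically $\A$-quasiconvex function $f$ with $c|z|^p\le f(z)\le C(1+|z|^p)$, $c>0$, and smooth $\A$-free fields $u_j$ such that
\[
u_j\overset{*}{\weakly}0\ \text{ in $L^\infty(\Omega;\R^m)$}\qquad\text{and}\qquad\limsup_{j\to\infty}\int_\Omega f(u_j)\dd x<\int_\Omega f(0)\dd x.
\]
\end{theorem}

This follows from Theorem~\ref{thm:grad} with $u_j=\nabla v(j\,\cdot)$. One mollifies $f$ at a small scale and adds a small multiple of $(1+|z|^2)^{p/2}$; both operations preserve \eqref{jensen}.

\begin{remark}
For this integrand the relaxation and homogenization formulas of \cite{BFL,FK} return $f$ itself, and they still do so with almost periodic correctors. The true limit energy at $u=0$ is smaller. Hence constant rank cannot be dropped from those theorems either.
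\end{remark}

In two classes of operators, periodic test fields are sufficient.

\begin{theorem}[Lower semicontinuity]\label{thm:lsc}
Assume that either
\begin{itemize}
\item[(i)] $d=2$, $\A$ satisfies (R), and $1<p<\infty$, or
\item[(ii)] $d$ is arbitrary, $\A$ satisfies (C), and $2\le p<\infty$.
\end{itemize}
A function $f$ with (H) is $\A$-quasiconvex if and only if
\[
\int_\Omega f(u)\dd x\le\liminf_{j\to\infty}\int_\Omega f(u_j)\dd x
\]
whenever $u_j\weakly u$ in $L^p(\Omega;\R^m)$ and $\A u_j\to\A u$ in $W^{-1,p}(\Omega;\R^l)$.
\end{theorem}

Necessity is seen from rescaled periodic fields, which are exactly $\A$-free. In particular, case (i) implies Theorem~\ref{thm:gradplane}.

\begin{remark}
Case (i) covers all hyperbolic systems $\partial_tu+B\partial_xu=0$ with rational speeds. Two speeds correspond to M\"uller's theorem \cite{Mul}. Case (ii) covers the operator of \cite{LMM} (for $p\ge2$) and the thin-film limit operators $\curl_0$ and $\operatorname{div}_0$ of \cite{KR,KK}.
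\end{remark}

\section{Aperiodic microstructures}\label{sec:counter}
In this section we prove Theorem~\ref{thm:grad}. It suffices to treat $d=3$ and $d=2$. For $d>3$ one appends zero columns, and then curl-free fields with values in $E$ do not depend on the additional variables.

\subsection{Construction tools}
We regard a complex matrix as a real one with twice as many rows, and obtain $E$ by stacking blocks. Let $\ell,\ell'$ be independent linear forms on $\R^d$ with integer coefficients. A \emph{block of type $(\ell)$} is a matrix $a\otimes\nabla\ell$ with $a\in\C^n$. A \emph{block of type $(\ell,\ell')$} is a matrix $G'\otimes\nabla\ell+G''\otimes\nabla\ell'$ with $G=(G'|G'')\in\C^{n\times2}$. We identify blocks with their coefficients $a$ and $G$, and set
\[
J(G)=\bigl(\operatorname{Im}(\overline{G'_k}\,G''_k)\bigr)_{k\le n}\in\R^n.
\]

By a \emph{test field} we mean a curl-free trigonometric polynomial $u:\R^d\to E$, with arbitrary real frequencies. Choose $\gamma\in\R^r$ with rationally independent entries such that $\Z^r\cdot\gamma$ contains all coordinates of all frequencies of $u$, and let $Z=\T^r$. Then $u(x)=U(x_1\gamma,\dots,x_d\gamma)$ for a trigonometric polynomial $U$ on $Z^d$, which we call the \emph{lift} of $u$. By Weyl's theorem,
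\[
\M(g(u))=\int_{Z^d}g(U)\qquad\text{for every continuous $g$.}
\]
Since $u$ is curl-free, the frequencies of a block of type $(\ell)$ are multiples of $\nabla\ell$, and those of a block of type $(\ell,\ell')$ are combinations of $\nabla\ell$ and $\nabla\ell'$. For the forms used below, the coefficients again lie in $\Z^r\cdot\gamma$. So the blocks of $U$ are functions of $\ell$, respectively of $(\ell,\ell')$, where the forms are now read as maps $Z^d\to Z$.

We say that $A:Z\to\Sb$ \emph{has frequency} $\lambda\in\Z^r$ if $\|A-t\,e(\lambda\cdot x)\|_{L^2}<1/4$ for some $t\in\Sb$. Distinct characters are orthogonal. Therefore the frequency is unique, and
\begin{align}\label{sumzero}
\text{if a product of at most four such functions is constant, their frequencies add up to zero.}
\end{align}
Note that $\min_t\|A-t\,e(\lambda\cdot x)\|_{L^2}^2=2-2|\hat A(\lambda)|$. The first part of the next lemma is the well-known Fourier form of the linearity test of \cite{BLR}. It is essential that no constant depends on $r$.

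\begin{lemma}[Almost additive functions]\label{lem:BLR}
a) Let $A,B,C:Z\to\Sb$ be measurable, $0\le\delta<1$, and
\[
\Bigl|\iint A(x)B(s)\overline{C(x+s)}\dd x\dd s\Bigr|\ge1-\delta.
\]
Then there is $\lambda\in\Z^r$ with $|\hat A(\lambda)|\ge1-\delta$ and $|\hat B(\lambda)\hat C(\lambda)|\ge1-\delta-\sqrt{2\delta}$.

b) Let $k,k',k'':Z\to\R$ be measurable with $k(y)+k'(s)=k''(y+s)$ outside a subset of $Z^2$ of measure at most $1/10$. If $k(y)\equiv\lambda\cdot y+c\pmod 1$ for some $\lambda\in\Z^r$ and $c\in\R$, then $\lambda=0$.
\end{lemma}

\begin{proof}
a) The integral equals $\sum\hat A\hat B\overline{\hat C}$, and $\sum|\hat B\hat C|\le1$. So the largest coefficient of $A$ has modulus at least $1-\delta$. By Parseval's identity the others have modulus at most $\sqrt{2\delta}$, which gives the second bound.

b) Let $\tau\in\R$. By a), $e(\tau k)$ has one Fourier coefficient of modulus at least $4/5$, and all others have modulus at most $3/5$. Since $\tau\mapsto e(\tau k)$ is continuous in $L^2$, the position of the large coefficient is locally constant in $\tau$. For $\tau=0$ it is the origin. Hence
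\[
\iint e\bigl(\tau(k(y)-k(y'))\bigr)\dd y\dd y'\ge\tfrac{16}{25}\qquad\text{for all $\tau$.}
\]
Averaging over $\tau\in(0,T)$ and letting $T\to\infty$ shows that $\{k(y)=k(y')\}$ has positive measure. So $k$ is constant on a set of positive measure. The level sets of a nontrivial character of $Z$ are null sets, and thus $\lambda=0$.
\end{proof}

Waves in three directions $\ell$, $\ell'$, $\ell+\ell'$ are familiar from \v Sver\'ak's example \cite{Sve}. Here they serve to disconnect a quasiconvex hull.

\begin{lemma}[Minors]\label{lem:minors}
Let $\nu$ be a compactly supported probability measure on $E$ with barycenter $z$ and $\int q\dd\nu=q(z)$ for all $2\times2$ minors $q$.

a) Let $a,a',a''\in\C$ be entries of blocks of types $(\ell)$, $(\ell')$, $(\ell+\ell')$, with $|a|=|a'|=1$ and $a''=aa'$ $\nu$-almost everywhere. Then all three vanish at $z$, or all three are unimodular at $z$ and $\nu$-almost everywhere constant.

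b) Suppose that a block of type $(\ell,\ell')$ is $\nu$-almost everywhere of the form $tG$ with $t\in\Sb$, for a fixed $G$ with $J(G)\ne0$. Then $t$ is $\nu$-almost everywhere constant.
\end{lemma}

\begin{proof}
a) The products in $a''=aa'$, $a=a''\overline{a'}$ and $a'=a''\overline a$ are linear combinations of minors, so these identities hold at $z$. The moduli are then all $0$ or all $1$. A unimodular function with unimodular mean is constant.

b) The entries of $J$ are multiples of minors, and $J(tG)=|t|^2J(G)$ for $t\in\C$. Hence $|\int t\dd\nu|=1$.
\end{proof}

The next lemma turns a rigidity property into an integrand. The idea of raising a function on one part of a disconnected hull is known for rank-one convexity, see \cite{Kir}.

\begin{lemma}[Separation]\label{lem:sep}
Suppose that $E$ has blocks $a_1,a_2\in\C^2$ of types $(x_1)$ and $(x_2)$. Let $K\subset E$ be compact with $|a_{i,\mu}|=1$ on $K$ for $i,\mu\in\{1,2\}$, and assume:
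\begin{itemize}
\item[(K1)] at every point of $K^{qc}\setminus K$ there is $\mu$ with $a_{1,\mu}=a_{2,\mu}=0$;
\item[(K2)] there is $\eps>0$ such that every test field $u$ with $\M(\dist(u,K))<\eps$ satisfies $|\M(a_{1,\mu})|>1/2$ for $\mu=1,2$.
\end{itemize}
Then $K$ is the zero set of a Lipschitz function $f:E\to[0,\infty)$ that is almost periodically quasiconvex on $E$.
\end{lemma}

\begin{proof}
Let $h$ be as in Theorem~\ref{thm:zhang} and $\delta=\min\{\eps/2,1/4\}$. Denote by $N_0$ and $N_1$ the open $\delta$-neighborhoods in $E$ of $K^{qc}\setminus K$ and of $K$, and let $N_*=E\setminus(N_0\cup N_1)$. By (K1), $N_0$ and $N_1$ have disjoint closures. Since $h$ is positive on the closed set $N_*$ and grows linearly, $h\ge c(1+\dist(\cdot,K))$ on $N_*$ for some $c>0$. Let $D$ be an upper bound for $\dist(\cdot,K)$ on $N_0$, and define
\[
f=\max\{Lh,\mathbf 1_{N_0}\},\qquad\text{where}\quad Lc=1+2(D+1)/\eps.
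\]
As $Lh>1$ on $\partial N_0$, the function $f$ is $L$-Lipschitz. Its zero set is $K$.

Let $u$ be a test field with mean $z$ and lift $U$. Morrey's theorem, applied to $u(j\,\cdot)$, gives $Lh(z)\le\M(Lh(u))\le\M(f(u))$. It remains to show that $\M(f(u))\ge1$ if $z\in N_0$. Let $\pi_0,\pi_1,\pi_*$ be the measures of the sets where $U$ lies in $N_0,N_1,N_*$, and put
\[
I=\int_{\{U\in N_*\}}\bigl(1+\dist(U,K)\bigr)\ge\pi_*.
\]
The events $B_i=\{\min_\mu|a_{i,\mu}|>1/2\}\subset Z^d$, $i=1,2$, are independent. We have $\{U\in N_1\}\subset B_1$, $\{U\in N_0\}\subset B_2^c$, and $B_1\cap B_2^c\subset\{U\in N_*\}$. Consequently $\pi_0\pi_1\le I$. Since $z\in N_0$, (K2) yields
\[
\eps\le\int\dist(U,K)\le\eps/2+D\pi_0+I.
\]
Multiplication by $\pi_1$ gives $\eps\pi_1/2\le(D+1)I$. Therefore $\M(f(u))\ge\pi_0+LcI\ge\pi_0+\pi_*+\pi_1=1$.
\end{proof}

In each example we construct a set $K$ with (K1) and (K2), and a smooth bounded map $v$ with $\nabla v\in K$ everywhere. Since $0\notin K$, Lemma~\ref{lem:sep} then proves Theorem~\ref{thm:grad}. Throughout, $\omega=(\sqrt2,1)$.

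\subsection{A counterexample of rational type ($d=3$)}\label{sec:3d}
Let $[\xi,\eta]=\xi_1\eta_1-2\xi_2\eta_2$, so that $[\omega,\omega]=0$. For a smooth compactly supported function $\psi$ on $\R^2$, define the Zak transform
\[
\mathsf Z\psi(\xi,\eta)=\sum_{k\in\Z^2}e([\xi,k])\,\psi(\eta-k),\qquad\xi,\eta\in\R^2.
\]
It is $\Z^2$-periodic in $\xi$, and
\begin{align}\label{zak}
\mathsf Z\psi(\xi,\eta+k)=e([\xi,k])\,\mathsf Z\psi(\xi,\eta)\qquad\text{for $k\in\Z^2$.}
\end{align}
For $\varphi\in C_c^\infty(\R^2;\R^n)$ put $\Psi(x,y)=\mathsf Z\varphi(x\omega,y\omega)$. Since $[\omega,k]=-[\omega,y\omega-k]$, we have
\begin{align}\label{gradPsi}
\nabla\Psi(x,y)=\mathsf G(x\omega,y\omega),\qquad\mathsf G:=\mathsf Z\bigl(-2\pi i[\omega,\cdot]\varphi\,\big|\,\partial_\omega\varphi\bigr).
\end{align}
Take the components $\varphi_k$ with supports of diameter less than $1$. If $\eta\equiv\eta'\bmod\Z^2$ and $\eta'\in\operatorname{supp}\varphi_k$, the $k$th entry of $J(\mathsf G(\xi,\eta))$ is $2\pi[\omega,\eta']\varphi_k(\eta')\partial_\omega\varphi_k(\eta')$. Every class in $\T^2$ has a representative with $[\omega,\eta']\ne0$. By compactness of $\T^2$ we can therefore fix $n$ and $\varphi$ such that $J(\mathsf G)$ vanishes nowhere. In particular, $|\mathsf G|$ is bounded above and away from zero.

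On $\R^3$ with coordinates $(x,y,s)$ consider
\[
\ell_1=x,\qquad\ell_2=y,\qquad\ell_3=s,\qquad\ell_4=x+s,\qquad\ell_5=y+s.
\]
Let $E$ consist of blocks $a_i\in\C^2$ of type $(\ell_i)$ for $i=1,\dots,5$, and blocks $G_{ij}\in\C^{n\times2}$ of type $(\ell_i,\ell_j)$ for $ij\in\{12,32,42,13,15\}$. Then $E$ is of rational type, with the five lines $\R\nabla\ell_i$ and the five planes spanned by these pairs $\nabla\ell_i,\nabla\ell_j$. Let $K$ be the set of all points
\begin{equation}\label{K3}
\begin{gathered}
a_1=\ee(\xi),\quad a_2=\ee(\eta),\quad a_3=\ee(\sigma),\quad a_4=\ee(\xi+\sigma),\quad a_5=\ee(\eta+\sigma),\\
G_{12}=t_1\mathsf G(\xi,\eta),\qquad G_{32}=t_2\mathsf G(\sigma,\eta),\qquad G_{42}=t_1t_2\mathsf G(\xi+\sigma,\eta),\\
G_{13}=t_3\mathsf G(\xi,\sigma),\qquad G_{15}=t_1t_3\mathsf G(\xi,\eta+\sigma),
\end{gathered}
\end{equation}
with $\xi,\eta,\sigma\in\R^2$ and $t\in\Sb^3$. We call the subset with given $(\xi,\eta,\sigma)$ a \emph{fiber}. By \eqref{zak}, adding $k\in\Z^2$ to $\eta$ amounts to multiplying $t_1$ by $e([\xi,k])$ and $t_2$ by $e([\sigma,k])$. Adding $k$ to $\sigma$ amounts to multiplying $t_3$ by $e([\xi,k])$. So a fiber depends only on the class of $(\xi,\eta,\sigma)$ in $\T^6$. This dependence is Lipschitz in the Hausdorff distance, and $K$ is compact.

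Let $v$ have the components $e(\omega_\mu\ell_i)/(2\pi i\omega_\mu)$ and $\Psi(\ell_i,\ell_j)$. This map is smooth and bounded. By \eqref{gradPsi}, $\nabla v(x,y,s)$ is the point \eqref{K3} with $(\xi,\eta,\sigma)=(x\omega,y\omega,s\omega)$ and $t=(1,1,1)$.

\begin{proposition}\label{prop:3d}
The set $K$ in \eqref{K3} satisfies (K1) and (K2).
\end{proposition}

\begin{proof}
Let $z\in K^{qc}$ and let $\nu$ be as in Theorem~\ref{thm:zhang}. Apply Lemma~\ref{lem:minors}\,a) to the entries of $(a_1,a_3,a_4)$ and $(a_2,a_3,a_5)$. Either there is $\mu$ such that all $a_{i,\mu}$ vanish at $z$, or $\nu$ is concentrated on one fiber. In the second case $\nu$ is a Dirac mass by Lemma~\ref{lem:minors}\,b), so $z\in K$. This proves (K1).

For (K2), take any sequence of test fields with $\M(\dist(u,K))\to0$. We must show that $|\M(a_{1,\mu})|\to1$. We work with the lifts $U$ and suppress the index of the sequence, on which $Z=\T^r$ depends as well. We write $\approx$ if the $L^1$-norm of a difference tends to zero, and \emph{most} means outside a set whose measure tends to zero.

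\step{Step 1: The blocks $a_i$ are close to characters.}
Normalizing the entries of the $a_i$ to modulus one changes them by $o(1)$ in $L^1$. Afterwards $a_1(x)a_3(s)\approx a_4(x+s)$ and $a_2(y)a_3(s)\approx a_5(y+s)$ entrywise. Lemma~\ref{lem:BLR}\,a) gives $\alpha,\beta\in\Z^r$ and $c_i\in\R^2$ with
\[
a_i(t)\approx\ee(\theta t+c_i),\qquad\theta t:=(\alpha\cdot t,\beta\cdot t).
\]
The same $\theta$ serves for all $i$ because both relations involve $a_3$, and we may take $c_4=c_1+c_3$ and $c_5=c_2+c_3$. It suffices to show that eventually $\alpha=\beta=0$.

\step{Step 2: Two functional equations.}
For $t\in Z$, let $\rho_i(t)\in[0,1)^2$ represent $\theta t+c_i$ modulo $\Z^2$, and let
\begin{align}\label{carry}
\kappa(y,s)=\rho_2(y)+\rho_3(s)-\rho_5(y+s)\in\Z^2.
\end{align}
By Step~1 and the Lipschitz dependence of the fibers, the distance from $U(x,y,s)$ to the fiber over $(\rho_1(x),\rho_2(y),\rho_3(s))$ tends to zero in $L^1$. Let $F_{ij}(t,t')$ be the phase of $G_{ij}(t,t')$ relative to $\mathsf G(\rho_i(t),\rho_j(t'))$. Then
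\begin{align}
F_{42}(x+s,y)&\approx F_{12}(x,y)\,F_{32}(s,y),\label{fe1}\\
F_{15}(x,y+s)&\approx F_{12}(x,y)\,F_{13}(x,s)\,e\bigl([\rho_1(x),\kappa(y,s)]\bigr).\label{fe2}
\end{align}
Indeed, by \eqref{zak} both are identities for points of the fiber. As $|\mathsf G|$ is bounded away from zero, the errors are at most a constant times the distance to the fiber.

\step{Step 3: Frequencies in $x$.}
Choose $\lambda(y)\in\Z^r$ measurably as the position of a largest Fourier coefficient of $F_{12}(\cdot,y)$. By \eqref{fe1} and Lemma~\ref{lem:BLR}\,a), this coefficient has modulus $1-o(1)$ for most $y$. By \eqref{fe2}, for most $(s,t)$ the function $A_{s,t}=F_{15}(\cdot,t)\overline{F_{13}(\cdot,s)}$ has frequency
\[
\Lambda(s,t)=\lambda(t-s)+\kappa_1(t-s,s)\,\alpha-2\kappa_2(t-s,s)\,\beta.
\]
Now $A_{s,t}\overline{A_{s,t'}}\,\overline{A_{s',t}}A_{s',t'}=1$. By \eqref{sumzero} and Fubini's theorem we can fix $(s',t')$ such that $\Lambda(s,t)=\Lambda(s',t)+\Lambda(s,t')-\Lambda(s',t')$ for most $(s,t)$. Thus there are measurable $\lambda',\lambda'':Z\to\Z^r$ with
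\begin{align}\label{cobound}
\lambda(y)+\lambda'(s)+\kappa_1(y,s)\,\alpha-2\kappa_2(y,s)\,\beta=\lambda''(y+s)\qquad\text{for most $(y,s)$.}
\end{align}

\step{Step 4: The arithmetic obstruction.}
Go far enough in the sequence that the exceptional set in \eqref{cobound} has measure at most $1/10$. Fix $i\le r$ and let $b=(\alpha_i,\beta_i)\in\Z^2$. In view of \eqref{carry}, the $i$th coordinate of \eqref{cobound} reads $k(y)+k'(s)=k''(y+s)$, where
\[
k=\lambda_i+[b,\rho_2],\qquad k'=\lambda'_i+[b,\rho_3],\qquad k''=\lambda''_i+[b,\rho_5].
\]
Modulo $1$, $k(y)$ equals $(\alpha_i\alpha-2\beta_i\beta)\cdot y$ plus a constant. Lemma~\ref{lem:BLR}\,b) gives $\alpha_i\alpha=2\beta_i\beta$, and in particular $\alpha_i^2=2\beta_i^2$. Since $\alpha_i$ and $\beta_i$ are integers, both vanish. This holds for every $i$.
\end{proof}

\subsection{A counterexample in the plane ($d=2$)}
Here the number $\sqrt2$ enters through a characteristic direction, and we use the one-dimensional Zak transform
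\[
\mathsf Z\psi(\xi)=\sum_{k\in\Z}e(k\xi_1)\psi(\xi_2-k),\qquad\mathsf Z\psi(\xi+k)=e(k_2\xi_1)\mathsf Z\psi(\xi)\quad\text{for $k\in\Z^2$.}
\]
For $\varphi\in C_c^\infty(\R;\R^n)$ let $\tilde\varphi(t)=\varphi'(t)-2\sqrt2\pi i\,t\varphi(t)$, $\mathsf F=\mathsf Z\tilde\varphi$, and $\mathsf G=(\mathsf F\,|\,2\pi i\,\mathsf Z\varphi)$. Then
\[
\Psi(t):=e(-t^2/\sqrt2)\,\mathsf Z\varphi(t\omega)\qquad\text{satisfies}\qquad\Psi'(t)=e(-t^2/\sqrt2)\,\mathsf F(t\omega).
\]
If the components of $\varphi$ have short supports, the entries of $J(\mathsf G)$ are the periodizations of $2\pi\varphi_k\varphi_k'$. We fix $\varphi$ such that $J(\mathsf G)$, and hence $\mathsf F$, vanishes nowhere.

Let $E$ consist of blocks $a_1,a_2,a_3\in\C^2$ of types $(x)$, $(y)$, $(x+y)$, blocks $F_k\in\C^n$ of type $(x+ky)$ and $G_k\in\C^{n\times2}$ of type $(x+ky,y)$ for $k=0,1,2,3$, and one further block
\[
\begin{pmatrix}b&b'\\b'&2b\end{pmatrix},\qquad b,b'\in\C.
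\]
Let $K$ be the set of all points
\begin{equation}\label{K2}
\begin{gathered}
a_1=\ee(\xi),\quad a_2=\ee(\eta),\quad a_3=\ee(\xi+\eta),\quad b=e(\xi_2+\eta_1),\quad b'=\sqrt2\,b,\\
F_k=t_k\mathsf F(\xi+k\eta),\qquad G_k=t_k\,e(\eta_2)\,\mathsf G(\xi+k\eta),
\end{gathered}
\end{equation}
with $\xi,\eta\in\R^2$ and $t_k\in\Sb$ subject to $t_0t_1^{-3}t_2^3t_3^{-1}=1$. Integer shifts of $\xi$ and $\eta$ multiply $t_k$ by $e(P(k))$ for a quadratic polynomial $P$, which preserves this relation. So the fibers again depend only on the class of $(\xi,\eta)$ in $\T^4$, in a Lipschitz way.

Let $v$ have the components $e(\omega_\mu\ell)/(2\pi i\omega_\mu)$ for $\ell=x,y,x+y$, together with
\[
\Psi(x+ky),\qquad e(y)\Psi(x+ky),\qquad(2\pi i)^{-1}e(x+\sqrt2y)\,(1,\sqrt2).
\]
It is smooth and bounded. Its gradient is the point \eqref{K2} with $\xi=x\omega$, $\eta=y\omega$ and $t_k=e(-(x+ky)^2/\sqrt2)$.

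\begin{proposition}
The set $K$ in \eqref{K2} satisfies (K1) and (K2).
\end{proposition}

\begin{proof}
Property (K1) follows from Lemma~\ref{lem:minors} as before, with part b) applied to the blocks $G_k$. For (K2) we keep the conventions of the previous proof. Its Step~1 gives $\theta=(\alpha,\beta)$ with $a_1(x)\approx\ee(\theta x+c)$ and $a_2(y)\approx\ee(\theta y+c')$, and we must show that eventually $\alpha=\beta=0$.

\step{Step 1: An irrational ratio.}
The entry $b$ is close to a unimodular multiple of $e(\beta\cdot x+\alpha\cdot y)$. So $(\gamma\cdot\beta,\gamma\cdot\alpha)$ is eventually a frequency of the last block of $u$. A rank-one matrix of that form has $b'=\pm\sqrt2\,b$. Since $u$ is curl-free, it follows that $\gamma\cdot\alpha=\pm\sqrt2\,\gamma\cdot\beta$. The entries of $\gamma$ are rationally independent, so it now suffices to prove that the integer vectors $\alpha$ and $\beta$ are linearly dependent.

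\step{Step 2: A functional equation.}
For $t\in\R^r$ let $\Phi_k(t)$ be the phase of $F_k(t)$ relative to $\mathsf F(\theta t+c+kc')$. For $q\in\Z^r$ we have
\begin{align}\label{twist}
\Phi_k(t+q)=\Phi_k(t)\,e\bigl(-(\beta\cdot q)(\alpha\cdot t+c_1+kc_1')\bigr).
\end{align}
Hence $\Pi(x,y)=\Phi_0(x)\Phi_1(x+y)^{-3}\Phi_2(x+2y)^3\Phi_3(x+3y)^{-1}$ is a function on $Z^2$. Comparison with the fiber over $(\theta x+c,\theta y+c')$ shows that $\Pi\approx1$.

Write $\Delta_h\Phi=\Phi(\cdot+h)\overline\Phi$. We apply such differences to $\Pi$ in the directions $(h,-h)$, $(2h',-h')$ and $(3h'',-h'')$. They eliminate $\Phi_1$, $\Phi_2$ and $\Phi_3$, and the result is a product of eight translates of $\Pi$ and $\overline\Pi$. Therefore
\begin{align}\label{cube}
\Delta_h\Delta_{2h'}\Delta_{3h''}\Phi_0(x)\approx1\qquad\text{on $Z^4$.}
\end{align}

\step{Step 3: The arithmetic obstruction.}
By \eqref{twist}, $A_h(x)=\Delta_h\Phi_0(x)\,e((\alpha\cdot h)(\beta\cdot x))$ is a function on $Z$ for each $h\in\R^r$. Multiplication by $2$ or $3$ preserves Haar measure. So the integral of the left-hand side of \eqref{cube} over $x,h',h''$ equals $\sum|\hat A_h|^4\le\max|\hat A_h|^2$. Thus $A_h$ has a frequency $\lambda(h)$ for most $h\in[0,1)^r$. Up to constant factors,
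\[
A_{h+h'}=A_h(\cdot+h')A_{h'},\qquad A_{h+q}(x)=A_h(x)\,e\bigl(((\alpha\cdot q)\beta-(\beta\cdot q)\alpha)\cdot x\bigr)\quad\text{for $q\in\Z^r$.}
\]
By the second identity, $k(h)=\lambda(h)-(\alpha\cdot h)\beta+(\beta\cdot h)\alpha$ is $\Z^r$-periodic on its domain. Extend it to $Z$ by using $\lambda=0$ on the rest of $[0,1)^r$. By the first identity and \eqref{sumzero}, $k(h)+k(h')=k(h+h')$ for most $(h,h')\in Z^2$. Modulo $1$, the $i$th coordinate of $k(h)$ is $(\alpha_i\beta-\beta_i\alpha)\cdot h$. Lemma~\ref{lem:BLR}\,b) gives $\alpha_i\beta=\beta_i\alpha$ for all $i$, as required.
\end{proof}

This completes the proof of Theorems~\ref{thm:grad} and~\ref{thm:counter}.

\section{Periodic approximation}\label{sec:periodic}
From here on, $\A$ satisfies (C), or (R) with $d=2$. We show that for these operators no obstruction of the above kind exists. Let $\mathcal V$ be the family of all coordinate subspaces in the first case. In the second case, let it consist of $\{0\}$, $\R^2$ and the lines on which the rank is not maximal. The sets
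\[
V^\circ=V\setminus\bigcup\{V'\in\mathcal V:V'\subsetneq V\},\qquad V\in\mathcal V,
\]
partition $\R^d$, and $\Pb$ is smooth on each of them. For $V\ne\{0\}$ let $\ell_V:\R^d\to\R^{\dim V}$ be the coordinate projection or a primitive integer linear form with kernel $V^\perp$. Given a finite set $\mathsf A$, the group $\Z^d$ acts on the compact space
\[
\mathsf Y=\prod_{V\ne\{0\}}\mathsf A^{\Z^{\dim V}}\qquad\text{by}\qquad(\sigma_xa)_V=a_V(\cdot+\ell_Vx).
\]
Periodic nilsequences, which appear in the next proof, were used for a related purpose by Candela and Sisask \cite{CS}.

\begin{lemma}[Density of periodic measures]\label{lem:dense}
Every invariant probability measure $\mu$ on $\mathsf Y$ is a weak$^*$ limit of invariant probability measures with finite support.
\end{lemma}

\begin{proof}
In case (C), sample $a$ from $\mu$, restrict each $a_V$ to $\{0,\dots,P-1\}^{\dim V}$, extend periodically, and apply a uniformly random shift. A fixed window misses the seams with probability $1-O(1/P)$.

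In the planar case write $a=(a_0,a_1,\dots,a_n)$. Here $a_0\in\mathsf A^{\Z^2}$, and $a_1,\dots,a_n\in\mathsf A^\Z$ belong to pairwise independent primitive forms $\ell_1,\dots,\ell_n$. By convexity we may assume that $\mu$ is ergodic. Then the law of each $a_i$, $i\ge1$, is ergodic for the shift $S$.

\step{Step 1: Removing $a_0$.}
Suppose that the law of $(a_1,\dots,a_n)$ is approximated by finitely supported invariant laws. Fix $B$ and take a common period $P$ divisible by $B$. Tile $(\Z/P\Z)^2$ by squares of side $B$, with an independent uniform offset. On each square, draw $a_0$ from its $\mu$-conditional law given the values of $(a_i\circ\ell_i)_{i\ge1}$ on that square, using a fixed law for patterns of probability zero. The joint law on a square converges to that of $\mu$, and a fixed window lies in one square with probability $1-O(1/B)$. So we may disregard $a_0$.

\step{Step 2: Reduction to nilsystems.}
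For real functions with $|F_i|\le1$ we claim that
\begin{align}\label{gvn}
\Bigl|\int\prod_{i=1}^nF_i(a_i)\dd\mu\Bigr|\le C\|F_1\|_{U^n}.
\end{align}
This is clear for $n=1$. For $n>1$ choose $x\in\Z^2\setminus\{0\}$ with $\ell_n(x)=0$, and let $c_i=\ell_i(x)$, which is nonzero for $i<n$. By the Cauchy--Schwarz inequality, the mean ergodic theorem for $\sigma_x$ and induction, the square of the left-hand side is at most
\[
\lim_{H\to\infty}\frac1H\sum_{h\le H}\int\prod_{i<n}(F_i\cdot F_i\circ S^{c_ih})(a_i)\dd\mu\le C\limsup_{H\to\infty}\frac1H\sum_{h\le|c_1|H}\|F_1\cdot F_1\circ S^h\|_{U^{n-1}}.
\]
H\"older's inequality bounds this by $C\|F_1\|_{U^n}^2$, which proves \eqref{gvn}. The same holds with any $F_i$ in place of $F_1$.

Fix $b\in\mathbb N$ and $\delta>0$, and let $F_i$ range over the indicator functions of words on $[-b,b]$. By \eqref{gvn} and Theorem~\ref{thm:HK}, the integral of the product is unchanged if each $F_i$ is conditioned on its factor $\mathcal Z$. Hence there are factor maps $a_i\mapsto\zeta_i$ onto nilsystems such that
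\begin{align}\label{nilapprox}
\Bigl|\int\prod F_i(a_i)\dd\mu-\int\prod F_i^\flat(\zeta_i)\dd\lambda\Bigr|\le\delta,
\end{align}
where $F_i^\flat=\E(F_i|\zeta_i)$ and $\lambda$ is the joint law of the $\zeta_i$. By Theorem~\ref{thm:leibman} we may take $\zeta_i\in G_i/\Gamma_i$ with $G_i$ connected and simply connected, where $S$ acts by $\exp X_i$. Then $x\in\Z^2$ acts on $G/\Gamma=\prod G_i/\Gamma_i$ by $\exp(\ell(x)X)$, with $\ell(x)X=(\ell_i(x)X_i)_i$. The ergodic measure $\lambda$ is the unique invariant measure on an orbit closure $N$. After conjugating the $\Gamma_i$, we may assume that $N$ contains the base point $\Gamma$.

\step{Step 3: Finite orbits in $N$.}
We use the rational structure that $\Gamma$ induces on the Lie algebra, see \cite[Chapter~5]{CG}. The closed group $H=\{g:gN=N\}$ acts transitively on $N$, so $H\cap\Gamma$ is cocompact in $H$. Therefore the Lie algebra $\mathfrak h$ of the identity component $H^0$ is rational, and $H^0(H\cap\Gamma)$ has finite index in $H$. Every $g\in H$ normalizes $H^0$, and the Baker--Campbell--Hausdorff formula gives $\log(gH^0)=\log g+\mathfrak h$. Some power of $g$ lies in $H^0(H\cap\Gamma)$, so this affine subspace is rational.

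It follows that the conditions
\[
\ell(x)X'\in\ell(x)X+\mathfrak h\qquad\text{for $x=(1,0)$ and $x=(0,1)$}
\]
define a rational affine subspace containing $X$. Choose rational points $X'$ in it that converge to $X$. For each of them, $x\mapsto\exp(\ell(x)X')$ is a homomorphism into $H$. (No commutation relation has to be preserved, because each factor is a one-parameter group.) By rationality, $\exp(PX_i')\in\Gamma_i$ for some $P\in\mathbb N$ and all $i$. So the orbit of the base point is a finite subset of $N$. Any limit of the uniform measures on these orbits is invariant under the original action, and hence equals $\lambda$.

\step{Step 4: Return to sequences.}
Fix $B>2b/\delta$. The conditional law of $a_i|_{[0,B)}$ given $\zeta_i$ is a measurable map into a simplex. Approximate it within $\delta$ in $L^1(\lambda;\ell^1)$ by a continuous map $\kappa_i$ from $G_i/\Gamma_i$ into that simplex. Take $P$ divisible by $B$. For each $i$, cut $\Z/P\Z$ into intervals $[t,t+B)$ with a uniform offset, and fill each interval with a word drawn from $\kappa_i(\exp(tX_i')\Gamma_i)$. All choices are independent. Finally apply $\sigma_x$ with $x$ uniform in $(\Z/P\Z)^2$. The resulting law is invariant and has finite support.

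Given $x$, the $n$ sequences are independent. Put $\zeta_i'=\exp(\ell_i(x)X_i')\Gamma_i$. Up to an error $\delta$, the conditional expectation of $F_i$ is
\[
\frac1B\sum_{s=b}^{B-1-b}\bigl\langle\kappa_i(\exp(-sX_i')\zeta_i'),F_i\circ S^s\bigr\rangle.
\]
As $X'\to X$, this converges uniformly to a continuous function of $\zeta_i'$. With the exact conditional law in place of $\kappa_i$, every term of the limit would equal $F_i^\flat$. So the limit is within $2\delta$ of $F_i^\flat$ in $L^1(\lambda)$. By Step~3 and \eqref{nilapprox}, the expectation of $\prod F_i$ is eventually within $C\delta$ of $\int\prod F_i\dd\mu$.
\end{proof}

Consider a measure-preserving action of $\R^d$ on a probability space, whose composition operators $T_x$ form a strongly continuous group. We write $g(D)$ for the functional calculus in which $T_x=e(x\cdot D)$. Fix an even function $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on the unit ball $B_1\subset\R^d$.

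\begin{proposition}\label{prop:random}
Let $p\ge2$ and let $f$ be $\A$-quasiconvex with (H). If the random vector $W\in L^p$ satisfies $\Pb(D)W=W$, then $\E f(z+W)\ge f(z)$ for all $z\in\R^m$.
\end{proposition}

\begin{proof}
Let $\chi_{V,R}(\xi)=\chi(R\xi^\perp)$, where $\xi^\perp$ is the projection of $\xi$ onto $V^\perp$. The operator $\chi_{V,R}(D)$ integrates the $T_x$ against a measure whose total variation does not depend on $R$. As $R\to\infty$ it converges strongly to $\mathbf 1_V(D)$ in $L^2$, hence in $L^p$ by density of $L^\infty$. So $W_V=\mathbf 1_{V^\circ}(D)W$ lies in $L^p$ and is invariant under $V^\perp$, and $W=\sum_{V\ne\{0\}}W_V$. Moreover, $g_{V,R}(D)W_V\to W_V$ in $L^p$ for
\[
g_{V,R}=\chi(\cdot/R)\prod_{V'\subsetneq V}(1-\chi_{V',R}).
\]
On $V$, the function $g_{V,R}\Pb$ is smooth, even, and compactly supported in $V^\circ$. It is the Fourier transform of a real Schwartz kernel $k_V$ on $V$, and $\int_Vk_V(t)T_{-t}W_V\dd t=g_{V,R}(D)W_V$.

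Approximate $W_V$ in $L^p$ by a function $W_V'$ of $W_V$ with values in a finite set $\mathsf A\subset\R^m$. For $h>0$, the formula $a_V(\ell_Vx)=T_{hx}W_V'$, $x\in\Z^d$, defines a random element of $\mathsf Y$ with invariant law $\mu$. For arbitrary $a\in\mathsf Y$ set
\[
w^a(x)=\sum_{V\ne\{0\}}\int_Vk_V(t)\,a_V\bigl(\lfloor\ell_V(x-t)/h\rfloor\bigr)\dd t,\qquad\Phi(a)=\int_Qf(z+w^a(hx))\dd x.
\]
Then $\Phi$ is continuous on $\mathsf Y$, and $w^{\sigma_xa}=w^a(\cdot+hx)$. If $a$ has period $P$, then $w^a$ is smooth and $hP\Z^d$-periodic. Its Fourier series shows that it is $\A$-free with mean zero. By $\A$-quasiconvexity, the average of $\Phi$ over every finite orbit is at least $f(z)$. Lemma~\ref{lem:dense} gives $\int\Phi\dd\mu\ge f(z)$.

Choosing first $R$, then the $W_V'$, and then $h$, we can make $\sup_x\E|w^a(x)-T_xW|^p$ arbitrarily small. By (H), $\int\Phi\dd\mu$ is then arbitrarily close to $\E f(z+W)$.
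\end{proof}

\section{Lower semicontinuity}\label{sec:lsc}
We now prove sufficiency in Theorem~\ref{thm:lsc}. No projection estimate is available. As in \cite{Mul,LMM}, we compare dyadic martingales with Fourier decompositions, but the interpolation inequalities of those papers are replaced by a compactness argument.

\subsection{Reductions}
Let $\mathcal R$ be the multiplier on $\T^d$ with symbol $\Ab(\xi/|\xi|)$ for $\xi\ne0$ and $0$ at the origin. A \emph{$p$-null sequence} is a $p$-equiintegrable sequence $(v_j)\subset L^p(\T^d;\R^m)$ with $v_j\weakly0$ and $\mathcal Rv_j\to0$ in $L^p$.

\begin{lemma}[Localization]\label{lem:loc}
Let $u_j,u$ be as in Theorem~\ref{thm:lsc}, and let $u_j-u$ generate the Young measure $(\mu_x)$. For almost every $x$, some $p$-null sequence generates the homogeneous Young measure $\mu_x$.
\end{lemma}

\begin{proof}
Fix $1<q<p$. Truncating a subsequence of $u_j-u$ at slowly increasing heights gives a $p$-equiintegrable sequence $\tilde v_j$ that differs from it by $o(1)$ in $L^q$. Let $x$ be a Lebesgue point of $y\mapsto\int g\dd\mu_y$ for $g=|\cdot|^p$ and for all $g$ in a countable dense subset of $C_0(\R^m)$. Take $\varrho_s\in C_c^\infty(Q;[0,1])$ with $\varrho_s\to1$ in $Q$ as $s\to0$. For fixed $s$, the periodic extensions of $\varrho_s\tilde v_j(x+s\,\cdot)$ converge weakly to zero. By compact embedding, their images under $\A$ tend to zero in $W^{-1,q}(\T^d)$.

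A diagonal sequence $(v_j)$ has the same two properties, generates $\mu_x$, and satisfies $\int|v_j|^p\to\int|\cdot|^p\dd\mu_x$. Hence it is $p$-equiintegrable. So is $(\mathcal Rv_j)$, because $\mathcal R$ is bounded on every $L^s$, $1<s<\infty$. As $\mathcal Rv_j\to0$ in $L^q$, the convergence holds in $L^p$.
\end{proof}

By the fundamental theorem on Young measures, it remains to prove that
\begin{align}\label{goal}
f(z)\le\int f(z+\cdot)\dd\mu\qquad\text{for every homogeneous $\mu$ generated by a $p$-null sequence.}
\end{align}

Until Section~\ref{sec:small} we assume $p\ge2$. Write
\[
\vartheta(w)=|w|^2+|w|^p,\qquad D_g(z,w)=g(z+w)-g(z)-\nabla g(z)\cdot w,
\]
and recall the uniform convexity estimate $\vartheta(w)\le CD_\vartheta(z,w)$. We may assume that $f$ is smooth, that $|\nabla^2f|+|\nabla^3f|\le C(1+|z|)^{p-2}$, and that for some $R_0$
\begin{align}\label{F}
D_f(z,w)\ge-C|w|^2\quad\text{for all $z,w$,}\qquad D_f(z,w)\ge0\quad\text{if $|z|\ge R_0$.}
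\end{align}
To see this, let $f\le g:=c(1+|z|^2)^{p/2}$ and replace $f$ by a mollification of $\max\{f,2g-k\}$. This preserves $\A$-quasiconvexity, and \eqref{goal} passes to the limit by dominated convergence. The new function is the sum of a uniformly convex function and a function in $C_c^\infty$. If $|z|$ is large and $z+w$ lies in the support of the latter, then $|w|$ is large, and \eqref{F} follows.

For $|z|\le R_0+1$, Taylor's formula gives
\begin{align}
|D_f(z+\zeta,w)-D_f(z,w)|&\le C(|\zeta|+|\zeta|^{p-1})\,\vartheta(w),\label{cont1}\\
|D_f(z,w)-D_f(z,w')|&\le C\bigl(|w|+|w'|+|w|^{p-1}+|w'|^{p-1}\bigr)|w-w'|.\label{cont2}
\end{align}

\subsection{An estimate at a single scale}

\begin{lemma}\label{lem:single}
For every $\eps>0$ there is $C_\eps$ such that for all $|z|\le R_0+1$ and $w,\psi\in C_c^\infty(\R^d;\R^m)$,
\[
\int D_f(z,w)\ge-\eps\int\bigl(\vartheta(w)+|\nabla w|^2+|\psi|^2\bigr)-C_\eps\int\bigl(|\A w|^2+|w-\Delta\psi|^2\bigr).
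\]
\end{lemma}

\begin{proof}
Suppose that $z_j,w_j,\psi_j$ violate the inequality with $C_\eps=j$, where $z_j\to z$. Let $\mathsf a_j$ and $\mathsf b_j$ be the two integrals on the right. Then $\mathsf a_j>0$, and $\mathsf b_j/\mathsf a_j\to0$ by \eqref{F}.

Take a Poisson point process in $\R^d\times(0,\infty)$ with constant intensity $1/\mathsf a_j$. For $g\in C_c^\infty$, let $\mathcal S_tg(x)$ be the sum of $g(x-y)$ over its points $(y,s)$ with $s\le t$, minus the expectation of this sum. The operator $\mathcal S_t$ is linear, commutes with derivatives, and satisfies $\E|\mathcal S_tg(x)|^2=(t/\mathsf a_j)\int|g|^2$. The process $\zeta_t=\mathcal S_tw_j(0)$ is a compensated compound Poisson process with bounded jumps and generator
\[
\mathcal L_jg(\zeta)=\frac1{\mathsf a_j}\int D_g(\zeta,w_j(y))\dd y.
\]
Since $\mathcal L_j\vartheta\le C(1+\vartheta)$, Dynkin's formula and Gronwall's lemma give $\E\vartheta(\zeta_t)\le Ct$ for $t\le1$. We have $\mathcal L_jf(z_j)\le-\eps$, so Dynkin's formula and \eqref{cont1} yield
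\[
\E f(z_j+\zeta_t)\le f(z_j)-\eps t+Ct^{3/2}\le f(z_j)-\eps t/2
\]
for a small $t>0$ independent of $j$, which we fix.

The fields $W_j=\mathcal S_tw_j$ have translation-invariant laws, and $\E(|W_j|^2+|\nabla W_j|^2)\le t$. So their laws are tight on $L^2_{\rm loc}(\R^d;\R^m)$. Let $W_\infty$ be a limit in law. By Fatou's lemma,
\[
\E\int_Q|W_\infty|^p<\infty\qquad\text{and}\qquad\E\int_Qf(z+W_\infty)<f(z).
\]
From $\E|\A W_j|^2\le t\mathsf b_j/\mathsf a_j$ we get $\A W_\infty=0$ almost surely. Let $\phi_R$ be a standard mollifier at scale $R$. Writing $W_j=\Delta\mathcal S_t\psi_j+\mathcal S_t(w_j-\Delta\psi_j)$, we find $\E|\phi_R*W_\infty(0)|^2\le CR^{-4}$.

Now let $\R^d$ act by translations, and put $W=\phi_\delta*W_\infty(0)\in L^p$. The last estimate shows that $\mathbf 1_{\{0\}}(D)W=0$. The constraint shows that $(\hat\phi\Ab)(D)W=0$ for every test function $\phi$. Hence $\Pb(D)W=W$. But $\E f(z+W)<f(z)$ for small $\delta$, which contradicts Proposition~\ref{prop:random}.
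\end{proof}

\subsection{Summation over the scales}

\begin{proposition}\label{prop:sum}
Let $p\ge2$, let $f$ be $\A$-quasiconvex with (H), and let $(v_j)$ be a $p$-null sequence. Then $\liminf_j\int_{\T^d}f(z+v_j)\ge f(z)$ for all $z\in\R^m$.
\end{proposition}

\begin{proof}
By equiintegrability we may again assume that $f$ is smooth and satisfies \eqref{F}--\eqref{cont2}. Pass to a subsequence along which the lower limit is a limit, and write $u=z+v_j$, suppressing $j$. We use parameters $\rho\in(0,1/2)$, $\eps>0$ and $M,L\in\mathbb N$. Constants depend on them only as indicated, and never on $j$.

Let $(x,y)$ be uniformly distributed in $\T^d\times\T^d$. Let $X_n$ be the average of $u$ over the cube containing $x$ in the dyadic grid of side $2^{-n}$ translated by $y$. This is a martingale, closed by $X_\infty=u(x)$. Put
\[
Y_n=X_{n+M}-X_n,\qquad\Sigma[g_n]=\frac1M\sum_{n\ge L}\E g_n.
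\]
Since $\E D_g(X_n,Y_n)=\E g(X_{n+M})-\E g(X_n)$, sums of such terms telescope. For $g=\vartheta$ we obtain $\Sigma[\vartheta(Y_n)]\le C$. For fixed $n$, $X_n\to z$ boundedly as $j\to\infty$, and therefore
\begin{align}\label{telescope}
\lim_{j\to\infty}\int f(u)-f(z)=\lim_{j\to\infty}\Sigma[D_f(X_n,Y_n)].
\end{align}

\step{Step 1: Freezing the base point.}
Let $B_n=\{|X_n-X_{n-L}|>2\rho\}$. We claim that along a subsequence depending only on $\rho$,
\begin{align}\label{freeze}
\delta_\rho(M):=\sup_L\limsup_{j\to\infty}\Sigma[\mathbf 1_{B_n}\vartheta(Y_n)]\to0\qquad\text{as $M\to\infty$.}
\end{align}
Define stopping times by $\tau_0=0$ and $\tau_{a+1}=\inf\{n>\tau_a:|X_n-X_{\tau_a}|>\rho\}$. On $B_n$, some $\tau_a$ lies in $(n-L,n]$. The numbers $\gamma_a(i)=\E\vartheta(X_{\tau_a+i})$ are bounded and nondecreasing in $i$. With $Y_\infty=0$, optional stopping gives $\E\vartheta(Y_{\tau_a+i})\le C(\gamma_a(i+M)-\gamma_a(i))$. We sum this over $i<L$ for $a<A$, and over all $i$ for $a=A$, to obtain
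\[
\Sigma[\mathbf 1_{B_n}\vartheta(Y_n)]\le\frac CM\sum_{a<A}\sum_{i=0}^{M-1}\bigl(\gamma_a(i+L)-\gamma_a(i)\bigr)+C\,\E\bigl[\vartheta(u)\mathbf 1_{\{\tau_A<\infty\}}\bigr].
\]
By orthogonality of martingale increments, $\{\tau_A<\infty\}$ has probability at most $C/(A\rho^2)$. So the last term tends to zero as $A\to\infty$, uniformly in $j$, by equiintegrability. Along a diagonal subsequence, each $\gamma_a(i)$ has a limit $\bar\gamma_a(i)$, and $\bar\gamma_a(i)$ increases to some $\bar\gamma_a$ as $i\to\infty$. In the limit, the inner sum is at most $\sum_{i<M}(\bar\gamma_a-\bar\gamma_a(i))=o(M)$, whatever the value of $L$. This proves \eqref{freeze}.

Let $Z_n=X_{n-L}$ and $G_n=\{|Z_n|\le R_0+1\}$. Then, pointwise,
\begin{align}\label{pointwise}
D_f(X_n,Y_n)\ge\mathbf 1_{G_n}D_f(Z_n,Y_n)-C(\rho+\mathbf 1_{B_n})\vartheta(Y_n).
\end{align}
On $B_n$ this follows from \eqref{F} and \eqref{cont2}, and on $G_n\setminus B_n$ from \eqref{cont1}. Elsewhere $|X_n|\ge R_0$, and the left-hand side is nonnegative.

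\step{Step 2: Smoothing and cut-off.}
Let $S_n$ be the multiplier with symbol $\chi(2^{-n}\xi)$, and $r_n=X_n-S_nu(x)$. We need a standard square function estimate, compare \cite{JKRW}. The relative position of $x$ in its cube is uniformly distributed and independent of $x$. Given this position, $u\mapsto r_n$ is a multiplier bounded by $C\min\{2^{-n}|\xi|,2^n/|\xi|\}$. Hence $\sum_n\E|r_n|^2\le C\|u\|_2^2$. Since also $|r_n|\le C\|u\|_\infty$, interpolation gives $\sum_n\E\vartheta(r_n)\le C\int\vartheta(u)$. Thus $w_n=(S_{n+M}-S_n)u$ satisfies
\[
\Sigma[\vartheta(Y_n-w_n)]\le C/M,\qquad\Sigma[\vartheta(w_n)]\le C.
\]
Choose $\varrho\in C_c^\infty(Q;[0,1])$ with $|\{\varrho\ne1\}\cap Q|\le1/M$. Let $\varrho_n$ consist of its rescaled copies on the cubes of side $2^{L-n}$ of the translated grid. By the same independence, $\Sigma[\vartheta(w_n-\varrho_nw_n)]\le C/M$. Now \eqref{cont2} and H\"older's inequality give
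\begin{align}\label{smooth}
\Sigma\bigl[\mathbf 1_{G_n}|D_f(Z_n,Y_n)-D_f(Z_n,\varrho_nw_n)|\bigr]\le CM^{-1/p}.
\end{align}

\step{Step 3: Conclusion.}
The frequencies of $w_n$ satisfy $2^n\le|\xi|\le2^{n+M+1}$. Let $\psi_n=\Delta^{-1}w_n$. On each cube of side $2^{L-n}$ the vector $Z_n$ is constant. There we apply Lemma~\ref{lem:single}, rescaled by the factor $2^n$, to $\varrho_nw_n$ and $\varrho_n\psi_n$. This gives
\begin{align*}
\Sigma[\mathbf 1_{G_n}D_f(Z_n,\varrho_nw_n)]\ge{}&-\eps\,\Sigma\bigl[\vartheta(w_n)+4^{-n}|\nabla(\varrho_nw_n)|^2+16^n|\psi_n|^2\bigr]\\
&-C_\eps\,\Sigma\bigl[4^{-n}|\A(\varrho_nw_n)|^2+|\varrho_nw_n-\Delta(\varrho_n\psi_n)|^2\bigr].
\end{align*}
We have $|\nabla^i\varrho_n|\le C_M2^{i(n-L)}$ for $i=1,2$. By Plancherel's identity, the first sum is at most $C_M$, and the second is at most $C_M(4^{-L}+\|\mathcal Rv_j\|_2^2)$. Together with \eqref{telescope}--\eqref{smooth}, this yields
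\[
\lim_{j\to\infty}\int f(u)-f(z)\ge-C\bigl(\rho+\delta_\rho(M)+M^{-1/p}\bigr)-C_M\eps-C_\eps C_M4^{-L}.
\]
Let $L\to\infty$, $\eps\to0$, $M\to\infty$ and $\rho\to0$, in this order.
\end{proof}

This proves \eqref{goal}, and thus Theorem~\ref{thm:lsc}, for $p\ge2$.

\subsection{Exponents $p<2$ in the plane}\label{sec:small}
Let $d=2$ and $1<p<2$. For $\delta>0$, let $\mathcal P_\delta$ be the multiplier that annihilates constants and has the symbol $\delta(\delta I+\Ab^T\Ab(\xi/|\xi|))^{-1}$. As functions of the angle, its entries are bounded by $1$ and are trigonometric rational functions of degree bounded independently of $\delta$. So their total variation is uniformly bounded. They are therefore superpositions of indicator functions of sectors, with bounded total weight. By M.~Riesz's theorem on half-plane multipliers, the $\mathcal P_\delta$ are uniformly bounded on each $L^s(\T^2)$, $1<s<\infty$. Moreover, $\|\mathcal R\mathcal P_\delta\|_{L^2\to L^2}\le\sqrt\delta$.

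Let $(v_j)$ be a $p$-null sequence that generates the homogeneous measure $\mu$. On functions of mean zero, $I-\mathcal P_\delta$ is the product of a smooth homogeneous multiplier and $\mathcal R$. Hence $\mathcal P_{\delta_j}v_j-v_j\to0$ in $L^p$ if $\delta_j\to0$ slowly enough. The truncations $v_j^k$ of $v_j$ at height $k$ converge weakly to a constant. So $(\mathcal P_{\delta_j}v_j^k)_j$ is bounded in $L^4$ and is a $2$-null sequence. Since $f$ also has quadratic growth, Proposition~\ref{prop:sum} gives
\[
\liminf_{j\to\infty}\int f(z+\mathcal P_{\delta_j}v_j^k)\ge f(z).
\]
On the other hand, by equiintegrability,
\[
\limsup_{j\to\infty}\|\mathcal P_{\delta_j}v_j^k-v_j\|_p\le C\sup_j\|v_j^k-v_j\|_p\to0\qquad\text{as $k\to\infty$.}
\]
A suitable diagonal sequence is therefore $p$-equiintegrable and generates $\mu$, and \eqref{goal} follows. The proof of Theorem~\ref{thm:lsc} is complete.\qed

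\end{document}
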